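\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\dist{\operatorname{dist}}
\def\inte{\operatorname{int}}

\title[The high activation energy limit for the half Laplacian]{The high activation energy limit for a reaction-diffusion equation with half Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit $\delta\to0$ of the combustion equation $\pa_t w+(-\Delta)^{1/2}w=-\delta^{-1}f(w/\delta)$. In the stationary theory, the coefficient $K$ in the expansion $w\approx K\dist^{1/2}$ at the free boundary takes a prescribed value $K_c$. We show that this condition is lost in the evolution problem. The front is frozen on the original time scale, and on the time scale $\log(1/\delta)$ it moves with normal velocity $\frac\pi2\log(K_c/K)$. This holds in every dimension $n\geq2$, for all times, in a viscosity sense for which we prove a comparison principle. For compactly supported data the time scale is $\sqrt{\log(1/\delta)}$, and the acceleration of the front is $\frac\pi2$ times the first eigenvalue of the unburnt region. This gives the extinction time explicitly, to leading order.
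\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper is concerned with the equation
\begin{equation}\label{eq:model}
\pa_t w+\Lambda w=-f_\delta(w)\quad\mbox{ in }\RR^n\times(0,\infty),\qquad w(\cdot,0)=w_0,
\end{equation}
where
$$\Lambda v(x)=(-\Delta)^{1/2}v(x)=c_n\,\mathrm{P.V.}\!\int_{\RR^n}\frac{v(x)-v(y)}{|x-y|^{n+1}}\,dy,\qquad f_\delta(w)=\frac1\delta f\Big(\frac w\delta\Big).$$
The function $f:\RR\to[0,\infty)$ is Lipschitz, positive on an interval $(0,\alpha)$ with $\alpha<1$, and zero elsewhere. We set
$$M=\int_\RR f(w)\,dw,\qquad K_c=2\sqrt{2M/\pi},\qquad L=\log(1/\delta).$$
The temperature is $1-w$, so $w$ is close to $0$ in the burnt region. The harmonic extension $u$ of $w$ to the upper half space satisfies $\pa_tu+\pa_\nu u=-f_\delta(u)$ on the boundary. Thus \eqref{eq:model} describes a fire on a ground which stores heat, below an atmosphere which conducts it instantaneously. For uniformly continuous data $0\le w_0\le1$, there is a unique solution $0\leq w_\delta\leq1$. It is classical for $t>0$ and obeys the comparison principle (see \cite[Section 2]{ZZ}).

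We want to know what happens in the high activation energy limit $\delta\to0$. For stationary solutions one is led to the thin one-phase problem \cite{CRS,PSS}:
\begin{equation}\label{eq:FBstat}
\Lambda w=0\ \mbox{ in }\{w>0\},\qquad \frac{w}{\dist(\cdot,\{w=0\})^{1/2}}=K_c\ \mbox{ on }\pa\{w>0\}.
\end{equation}
Caffarelli, Mellet and Sire \cite{CMS} studied the evolution model in which heat is stored in the atmosphere instead of the ground. For that model they expected the free boundary condition in \eqref{eq:FBstat} to persist, and they found explicit traveling waves which satisfy it. They also pointed out that \eqref{eq:model} is an equation of a different nature, for which even the existence of traveling waves was unclear. It is now known that \eqref{eq:model} has no traveling wave connecting $0$ to $1$ \cite{GH}. To our knowledge, its singular limit has not been identified.

We will see that this limit is not the evolution version of \eqref{eq:FBstat}. The reason is that $\pa_t$ and $\Lambda$ have the same order. The explicit traveling wave of $\pa_tw+\Lambda w=0$ with a burnt region advancing at speed $c$ is
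\begin{equation}\label{eq:gamma}
(x-ct)_+^{\gamma},\qquad \gamma=\gamma(c)=\frac12-\frac1\pi\arctan c,
\end{equation}
and its exponent depends on the speed. The reaction zone has width $\delta^2$, and $w$ is of order $\delta$ there. If $c$ is small, $w$ should therefore behave like $K_c\,\delta\,(s/\delta^2)^{\gamma}$ at distance $s\gg\delta^2$ from the front. At macroscopic distances this is close to $Ks^{1/2}$, with
\begin{equation}\label{eq:match}
K=K_c\,\delta^{1-2\gamma}\approx K_c\,e^{-2cL/\pi}.
\end{equation}
So any value of $K$ can be produced by a speed of order $1/L$, and \eqref{eq:match} should be read as a law of motion.

\subsection{Main results}
Let $n\geq2$. For a bounded set $E\subset\RR^n$, open or closed, let $u_E$ be the supremum of all upper semicontinuous functions $0\le v\le1$ which vanish on $E$ and satisfy $\Lambda v\le0$ in $\RR^n$. Such inequalities are understood in the viscosity sense \cite{CSi}. Almost everywhere, $1-u_E$ is the usual equilibrium potential of $E$ \cite{Lan}. We define
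$$K[v](x_0)=\liminf_{r\to0}\frac{\int_{B_r(x_0)}v}{\int_{B_r(0)}(x_n)_+^{1/2}},\qquad K(E,x_0)=K[u_E](x_0).$$
When $E$ is smooth, $K(E,\cdot)$ is the boundary value of $u_E/\dist(\cdot,E)^{1/2}$. The limit problem is the following law for the outer normal velocity $V$ of the burnt set $E(\tau)$:
\begin{equation}\label{eq:law}
V=H\big(K(E(\tau),x)\big)\quad\mbox{ on }\pa E(\tau),\qquad H(K)=\frac\pi2\log\frac{K_c}{K}.
\end{equation}
We set $H(0)=+\infty$ and $H(\infty)=-\infty$. The equilibria of \eqref{eq:law} solve \eqref{eq:FBstat}.

Since fronts may collide or disappear, we need a weak formulation. For $\mathcal X\subset\RR^n\times[0,\infty)$ we write $\mathcal X(\tau)$ for the slice at time $\tau$. We say that $\mathcal X$ \emph{does not jump} if for all $r,T>0$ there is $\theta>0$ such that
$$\mathcal X(\tau')\subset\mathcal X(\tau)+B_r\qquad\mbox{ whenever }0<\tau\le\tau'\le\min(\tau+\theta,T).$$
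A \emph{test function} at $(x_0,\tau_0)$, $\tau_0>0$, is a $C^2$ function $\phi$ which vanishes at that point and has $\nabla_x\phi\neq0$ there. Its velocity is $V_\phi=-\pa_\tau\phi/|\nabla_x\phi|$, evaluated at $(x_0,\tau_0)$.

\begin{definition}\label{def:visc}
Let $\cA$ be closed and $\cB$ be relatively open in $\RR^n\times[0,\infty)$, both bounded on bounded time intervals.
\begin{enumerate}
\item $\cA$ is a \emph{subsolution} of \eqref{eq:law} if it does not jump, and if
$$V_\phi\le H(K(\cA(\tau_0),x_0))$$
for every test function at a point $(x_0,\tau_0)\in\cA$ such that $\cA\subset\{\phi\le0\}$ near that point for $\tau\le\tau_0$.
\item $\cB$ is a \emph{supersolution} if its complement does not jump, and if
$$V_\phi\ge H(K(\cB(\tau_0),x_0))$$
for every test function at a point $(x_0,\tau_0)\notin\cB$ such that $\{\phi<0\}\subset\cB$ near that point for $\tau\le\tau_0$.
\item A \emph{viscosity solution} starting from a compact set $E_0$ is a pair $\cB\subset\cA$ as above, with $\cA(0)=E_0$ and $\cB(0)=\inte E_0$.
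\end{enumerate}
\end{definition}

Let $u_\delta(x,\tau)=w_\delta(x,\tau L)$, and let $u_*$ and $u^*$ be the lower and upper limits of $u_\delta(x',\tau')$ as $(x',\tau',\delta)\to(x,\tau,0)$. There are two natural notions of limiting burnt set:
\begin{equation}\label{eq:AB}
\begin{aligned}
\cA&=\{u_*=0\},\\
\cB&=\{(x,\tau)\,;\ u_\delta/\delta\to0\mbox{ uniformly in a neighborhood of }(x,\tau)\}.
\end{aligned}
\end{equation}
Our main result is that they move according to \eqref{eq:law}.

\begin{theorem}\label{thm:1}
Let $n\ge2$, let $0\le w_0\le1$ be continuous with $w_0(x)\to1$ as $|x|\to\infty$, and let $E_0=\{w_0=0\}$. Then the pair \eqref{eq:AB} is a viscosity solution of \eqref{eq:law} starting from $E_0$, and
\begin{equation}\label{eq:sandwich}
u_{\cA(\tau)}\le u_*(\cdot,\tau)\le u^*(\cdot,\tau)\le u_{\cB(\tau)}\qquad\mbox{ for all }\tau>0.
\end{equation}
\end{theorem}

The statement on the initial datum implies that the front does not move during times $t=o(L)$. On the original time scale, the limit therefore solves the linear equation in the initial unburnt region, whatever the value of $M$.

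We say that $E_0$ is \emph{well posed} if the following two properties hold. First, the sets $\cA$, $\cB$ of all viscosity solutions starting from $E_0$ coincide up to null sets of $\RR^{n+1}$. Second, for any such solution, any $f$ with integral $M$ and any $w_0$ as above with zero set $E_0$,
$$u_\delta(x,\tau)\longrightarrow u_{\cA(\tau)}(x)\qquad\mbox{ for a.e. }(x,\tau),\mbox{ as }\delta\to0.$$

\begin{theorem}\label{thm:2}
Let $n\ge2$.
\begin{enumerate}
\item If $\cA$ is a subsolution, $\cB$ is a supersolution and $\cA(0)\subset\cB(0)$, then $\cA\subset\cB$.
\item Let $(E^\beta)$ be compact sets, indexed by an interval, with $E^\beta\subset\inte E^{\beta'}$ for $\beta<\beta'$. Then $E^\beta$ is well posed for all but countably many $\beta$.
\item Every closed ball is well posed. Until it vanishes, its radius solves
\begin{equation}\label{eq:ball}
R'(\tau)=\frac\pi4\log\frac{R(\tau)}{R_c},\qquad R_c=\frac1M\left(\frac{\Gamma(\frac n2)}{\Gamma(\frac{n-1}2)}\right)^2 .
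\end{equation}
\item Every compact union of closed balls of a fixed radius $r>R_c$ is well posed.
\end{enumerate}
\end{theorem}

In the physical dimension $n=2$, the critical radius for ignition is thus $1/(\pi M)$.

When the unburnt region is bounded, which is the setting of Caffarelli and V\'azquez \cite{CV}, nothing sustains $w$. It decays exponentially, so $\log(1/K)$ grows and the front accelerates. In this case the limit can be computed for an essentially arbitrary shape. Let $\Omega$ be a nonempty bounded open set, equal to the interior of its closure, and let
$$D(x)=\dist(x,\RR^n\setminus\Omega)-\dist(x,\Omega),\qquad \Omega_r=\{D>r\},\qquad R=\max D.$$
Let $\lambda(r)$ be the first Dirichlet eigenvalue of $\Lambda$ in $\Omega_r$. We denote by $r(\tau)$ the solution of
\begin{equation}\label{eq:newton}
r''=\frac\pi2\,\lambda(r),\qquad r(0)=r'(0)=0.
\end{equation}
It is the strictly increasing solution of $(r')^2=\pi\int_0^r\lambda$, and it reaches $R$ at time
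$$T_*=\int_0^R\Big(\pi\int_0^r\lambda(s)\,ds\Big)^{-1/2}dr.$$

\begin{theorem}\label{thm:3}
Let $n\ge1$, and let $0\le w_0\le1$ be continuous with $\{w_0>0\}=\Omega$. For $0<\tau<T_*$ we have, as $\delta\to0$,
$$
\begin{array}{ll}
L^{-1/2}\log w_\delta(x,\tau\sqrt L)\longrightarrow-\frac2\pi\, r'(\tau)\qquad&\mbox{ if }D(x)>r(\tau),\\[4pt]
w_\delta(x,\tau\sqrt L)=o(\delta)&\mbox{ if }D(x)<r(\tau).
\end{array}
$$
The extinction time $T_\delta=\inf\{t\,;\ \sup w_\delta(\cdot,t)\le\alpha\delta/2\}$ satisfies
$$T_\delta=(T_*+o(1))\sqrt{\log(1/\delta)}.$$
\end{theorem}

For a ball of radius $R$ one finds $T_*=R/\sqrt{\lambda_1}$, where $\lambda_1$ is the first eigenvalue of the unit ball.

\medskip

For the usual Laplacian, the high activation energy limit has a long history; see \cite{BCN,CV,W}, and \cite{FB} for recent work on the rate of convergence. There the front moves on the original time scale, and the free boundary condition does not involve the velocity. Traveling waves for boundary reactions are constructed in \cite{CMS,CCM}, and for $(-\Delta)^s$ with $s>1/2$ in \cite{MRS}. Propagation for $s\le1/2$ and fixed $\delta$ is studied in \cite{GH,ZZ}. A logarithmic time scale also appears for the half Laplacian with a balanced bistable reaction \cite{IS}, but the limit there is the local motion by mean curvature.

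Several of our tools have a known origin. The exponent \eqref{eq:gamma} occurs in the obstacle problem with critical drift \cite{FR}, and speed dependent exponents occur in the physics of frictional cracks \cite{BM}. The stationary reaction zone is Barenblatt's cohesive crack tip \cite{Bar}, and the identity which gives $K_c$ is a form of Rice's integral \cite{Rice} (see also \cite{CSM}). We use the relaxed limits of \cite{BP} and the geometric approach of \cite{BS}. Definition \ref{def:visc} and the comparison argument are modeled on \cite{Card,CL}. As in \cite{CMS}, the barriers are regularizations of explicit waves. The new difficulty is that we must regularize a family of waves with varying homogeneity, for the given $f$, and without losing any constant in \eqref{eq:match}.

\begin{remark}
In the model of \cite{CMS} the time derivative is of lower order near the front, and the exponent is $1/2$ at every speed. This explains why the two models behave differently. We do not treat that model, nor $(-\Delta)^s$ with $s\neq1/2$. As with other geometric flows, we do not claim that every compact set is well posed.
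\end{remark}

\medskip
\noindent{\bf Outline of the paper.} In Section \ref{sec:reg} we regularize the waves \eqref{eq:gamma}. In Section \ref{sec:bar} we bend them into radial barriers for \eqref{eq:model}. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}. Section \ref{sec:last}, which only uses Section \ref{sec:bar}, contains the proof of Theorem \ref{thm:3}.

\section{Explicit traveling waves and their regularization}\label{sec:reg}

\subsection{Explicit traveling waves}
In this section $n=1$, so that $c_n=1/\pi$. For $\gamma\in(0,1)$, let $P_\gamma(s)=s_+^\gamma$. In polar coordinates, its harmonic extension is $\varrho^\gamma\sin(\gamma(\pi-\vartheta))/\sin\pi\gamma$. Taking the normal derivative at $\vartheta=0$ and $\vartheta=\pi$, we get
\begin{equation}\label{eq:P}
\Lambda P_\gamma=\cot(\pi\gamma)\,P_\gamma'-\frac{\gamma}{\sin\pi\gamma}\,|s|^{\gamma-1}\mathbf 1_{\{s<0\}},
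\end{equation}
both for $s\neq0$ and in the sense of distributions. Since $\cot(\pi\gamma(c))=c$, this justifies \eqref{eq:gamma}.

We regularize by convolution. For $\mu\in L^3(\RR)$ with compact support and $\gamma\in[\frac25,\frac35]$, let
$$W_\gamma[\mu]=P_\gamma*\mu,\qquad h_\gamma[\mu](s)=\frac{\gamma}{\sin\pi\gamma}\int_s^\infty(a-s)^{\gamma-1}\mu(a)\,da .$$
Then $W_\gamma[\mu]$ has a H\"older continuous derivative, and
\begin{equation}\label{eq:Wh}
\Lambda W_\gamma[\mu]-\cot(\pi\gamma)\,W_\gamma[\mu]'=-h_\gamma[\mu].
\end{equation}
As $\gamma\to1/2$, H\"older's inequality shows that $W_\gamma[\mu]\to W_{1/2}[\mu]$ locally uniformly and $h_\gamma[\mu]\to h_{1/2}[\mu]$ uniformly. The point of this construction is that a single $\mu$ serves for all small speeds, while \eqref{eq:Wh} remains exact at all distances. We will prove:

\begin{proposition}\label{prop:inner}
Let $0<\kappa<\frac12\min(K_c,\alpha)$. There exist $\eta\in(0,\kappa)$, $b>1$ and $\mu^\pm\in L^3(\RR)$ supported in $[-b,b]$, with
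$$K^\pm:=\int\mu^\pm\in(K_c-\kappa,K_c+\kappa),$$
such that for all $\gamma$ close enough to $1/2$ the functions $W^\pm=W_\gamma[\mu^\pm]\pm\eta$ and $h^\pm=h_\gamma[\mu^\pm]$ satisfy:
\begin{enumerate}
\item $h^-(s)\ge f(w)$ if $|s|\le b$ and $|w-W^-(s)|\le\eta/8$;
\item $h^+(s)\le f(w)$ if $s\le b$ and $|w-W^+(s)|\le\eta/8$;
\item $W^+\ge3\eta/4$ in $\RR$, and $W_\gamma[\mu^\pm](s)\ge K_cs^\gamma/4\ge\alpha+1$ for $s\ge b$.
\end{enumerate}
\end{proposition}

\subsection{The stationary reaction zone}
We use the half integral and its adjoint on $(0,\infty)$:
$$I\psi(x)=\frac1{\sqrt\pi}\int_0^x\frac{\psi(a)}{\sqrt{x-a}}\,da,\qquad I^*h(x)=\frac1{\sqrt\pi}\int_x^\infty\frac{h(a)}{\sqrt{a-x}}\,da .$$
Recall that $I1=2\sqrt{x/\pi}$ and $I^*I^*h(x)=\int_x^\infty h$. The constant $1$ in the next inequality is what allows us to reach $K_c$.

\begin{lemma}\label{lem:weak}
For all $\psi\in L^2(0,\infty)$ we have $|\{I\psi\ge I1\}|\le\|\psi\|_2^2$.
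\end{lemma}

\begin{proof}
For $x<x'$, the kernel of $II^*$ is
$$G(x,x')=\frac2\pi\operatorname{artanh}\sqrt{\frac x{x'}}=\frac{\sqrt{xx'}}\pi\int_0^1\frac{d\theta}{\sqrt\theta\,\big((x'-x)+(1-\theta)x\big)}.$$
Hence $G(x,x')/\sqrt{xx'}$ decreases when $x$ and $x'-x$ increase.

Let $S$ be a bounded subset of $\{I\psi\ge I1\}$ with measure $\ell>0$, and let $X:(0,\ell)\to S$ be its increasing measure preserving parametrization. Then $X(\sigma)\ge\sigma$ and $X(\sigma')-X(\sigma)\ge\sigma'-\sigma$ for $\sigma<\sigma'$. The function $\nu_0(\sigma)=(\pi(\ell-\sigma))^{-1/2}\mathbf 1_{(0,\ell)}$ satisfies $I^*\nu_0=\mathbf 1_{(0,\ell)}$. Define $\nu$ on $S$ by $\nu(X(\sigma))=\nu_0(\sigma)\sqrt{\sigma/X(\sigma)}$, and by $0$ elsewhere. Then
$$\int\nu\,I1=\int\nu_0\,I1=\ell,\qquad \|I^*\nu\|_2^2=\iint G\,\nu\otimes\nu\le\iint G\,\nu_0\otimes\nu_0=\ell .$$
It follows that $\ell\le\int\nu\,I\psi=\int\psi\,I^*\nu\le\sqrt\ell\,\|\psi\|_2$.
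\end{proof}

\begin{lemma}\label{lem:stat}
Let $g\ge0$ be a Lipschitz function on $\RR$ with compact support in $[0,\infty)$ and $M_g=\int g>0$. For every $\eps>0$ there is $\mu\in L^3(\RR)$, with compact support in $[-1,\infty)$, such that $|\int\mu-2\sqrt{2M_g/\pi}|<\eps$, $W_{1/2}[\mu]\ge0$, and:
\begin{enumerate}
\item for $s\le0$, $W_{1/2}[\mu](s)<\eps$ and $0\le h_{1/2}[\mu](s)<\eps$;
\item for $s>0$, $h_{1/2}[\mu](s)=g(w)$ for some $w$ with $|w-W_{1/2}[\mu](s)|<\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a solution on the half line.} Fix $m_\infty>\sqrt{2M_g}$, and let $g$ vanish on $[A,\infty)$. We minimize over $\psi\in L^2(0,\infty)$ the functional
$$J(\psi)=\frac12\|\psi\|_2^2-\int_0^\infty N(W)\,dx,\qquad W=I(m_\infty-\psi),\quad N(w)=\int_w^\infty g .$$
Choose $m_1\in(\sqrt{2M_g},m_\infty)$. There is $x_1$ such that $W(x)<A+1$ and $x\ge x_1$ imply $I\psi(x)\ge m_1I1(x)$. Lemma \ref{lem:weak} gives
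\begin{equation}\label{eq:meas}
|\{W<A+1\}|\le x_1+m_1^{-2}\|\psi\|_2^2 .
\end{equation}
Since $0\le N\le M_g\mathbf 1_{(-\infty,A)}$ and $M_g/m_1^2<1/2$, $J$ is coercive. Young's inequality gives $\|I\psi\|_{L^4(0,2\rho)}\le C\rho^{1/4}\|\psi\|_2$. Summing over dyadic intervals, we obtain
$$|\{x>\rho\,;\ W<A\}|\le C\|\psi\|_2^4/\rho\qquad\mbox{ for }\rho\ge x_1.$$
As $I$ is compact on each $L^2(0,\rho)$, the second term of $J$ is weakly continuous on bounded sets. So $J$ has a minimizer $\psi$.

By \eqref{eq:meas} we may differentiate $J$ along continuous compactly supported perturbations. We find
$$\psi=I^*h,\qquad h=g(W)\in L^1\cap L^\infty.$$
Thus $\psi$ is nonnegative, bounded, and tends to $0$ at infinity. Consequently $W\le m_\infty I1$ and $W\to\infty$, so that $h$ and $\psi$ have bounded support.

Let $m=m_\infty-\psi$ and $m_0=m(0)$. Since $m$ is bounded, $W$ and $h$ are in $C^{1/2}$, and then $m\in C^\beta$ for all $\beta<1$. Therefore $W'=O(x^{-1/2})$, $h'=O(x^{-1/2})$, and $m'=-I^*h'=O(1+|\log x|)$ belongs to $L^3$. Extending $W$ by $0$ for $x\le0$, we have
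$$W=\frac2{\sqrt\pi}\Big(m_0P_{1/2}+P_{1/2}*(m'\mathbf 1_{(0,\infty)})\Big).$$
By \eqref{eq:P}, $\Lambda W=-I^*m'=-h$ in $(0,\infty)$. At a negative minimum of $W$ we would have $h=0$ and $\Lambda W<0$. Hence $W\ge0$ and $m_0\ge0$. Finally,
$$M_g=\int_0^\infty hW'=\int_0^\infty h\Big(\frac{m_0}{\sqrt{\pi x}}+Im'\Big)=m_0\psi(0)-\int_0^\infty\psi\psi'=\frac{m_\infty^2-m_0^2}2 .$$
Thus $m_0>0$, and $m_0\to0$ as $m_\infty\downarrow\sqrt{2M_g}$. In the rest of the proof, the constants are uniform in this limit.

\smallskip
\emph{Step 2: a Hopf estimate.} The function $\zeta(x)=(x(2-x))_+^{1/2}$ satisfies $\Lambda\zeta=1$ in $(0,2)$. Since $W/\zeta\to m_0\sqrt{2/\pi}<m_0$ at $0^+$, the function $q=W-m_0\zeta$ attains a negative minimum at some $\bar x\in(0,2)$. There $W<m_0$, so $h(\bar x)\le Cm_0$ and
$$Cm_0\ge-\Lambda q(\bar x)=\frac1\pi\int_\RR\frac{q(a)-q(\bar x)}{(a-\bar x)^2}\,da\ge\frac1{4\pi}\int_0^\infty\frac{q(a)}{(1+a)^2}\,da .$$
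We deduce
\begin{equation}\label{eq:hopf}
\int_0^\infty\frac{W(a)}{(1+a)^2}\,da\le Cm_0 .
\end{equation}

\emph{Step 3: smoothing the tip.} For $s<0$, let $Q(s)=\pi^{-1/2}\int_0^\infty(x-s)^{-1/2}m'(x)\,dx$. Using $m'=-I^*h'$ and an integration by parts,
$$Q(s)=-\frac2\pi\int_0^\infty h'(a)\arctan\sqrt{\frac a{|s|}}\,da=\frac1\pi\int_0^\infty\sqrt{\frac{|s|}a}\,\frac{h(a)}{a+|s|}\,da .$$
Since $0\le h(a)\le C\min(1,\sqrt a)\le Ca^{1/4}$, we get $0\le Q(s)\le C|s|^{1/4}$. On the other hand, \eqref{eq:P} and \eqref{eq:hopf} give
$$Q(s)\le Q(s)+\frac{m_0}{\sqrt{\pi|s|}}=-\Lambda W(s)=\frac1\pi\int_0^\infty\frac{W(a)}{(a+|s|)^2}\,da\le Cm_0\max(1,s^{-2}).$$
Hence $Q\to0$ uniformly as $m_0\to0$. We now take
$$\mu=\frac2{\sqrt\pi}\big(m_0\mathbf 1_{(-1,0)}+m'\mathbf 1_{(0,\infty)}\big).$$
Then $\int\mu=2m_\infty/\sqrt\pi$ and $0\le W_{1/2}[\mu]-W\le Cm_0$. Moreover $h_{1/2}[\mu]=g(W)$ for $s>0$, and $0\le h_{1/2}[\mu]\le Q+Cm_0$ for $s<0$. The lemma follows by taking $m_\infty$ close to $\sqrt{2M_g}$.
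\end{proof}

\subsection{Proof of Proposition \ref{prop:inner}}
Consider
$$g^-(w)=\max_{|w'-w+\eta|\le\eta/2}f(w'),\qquad g^+(w)=\min\Big(\frac{w_+}\eta,\ \min_{|w'-w-\eta|\le\eta/2}f(w')\Big).$$
Both functions satisfy the hypotheses of Lemma \ref{lem:stat} for small $\eta$, and their integrals tend to $M$ as $\eta\to0$. We fix $\eta<\kappa$ so that $2\sqrt{2M_{g^\pm}/\pi}$ is within $\kappa/3$ of $K_c$. We then apply the lemma with
$$\eps<\min\Big(\frac\kappa3,\ \frac\eta4,\ \frac12\min_{[\eta/2,3\eta/2]}f\Big),$$
and call $\mu_0^\pm$ the resulting functions. Choose $b$ so large that they are supported in $[-1,b-1]$, that $K_c(b-1)^{2/5}/4\ge\alpha+1$, and that $W_\gamma[\mu_0^\pm](s)\ge K_cs^\gamma/3$ for $s\ge b-1$ and $\gamma\in[\frac25,\frac35]$. Let
$$\mu^\pm=\mu_0^\pm\mp\theta\,\mathbf 1_{(b-1,b)},\qquad 0<\theta<\min(\kappa/3,K_c/12).$$

For $s\ge b-1$ we have $W_\gamma[\mu^\pm]\ge K_cs^\gamma/4\ge\alpha+1$ and $h^+\le0\le h^-$. This proves all the claims in that range.

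For $s\le b-1$, the added term does not change $W_\gamma$. It increases $h^-$ and decreases $h^+$, by an amount which is bounded below on $[-b,b-1]$. Take first $\gamma=1/2$, and $w$ with $|w-W^\pm(s)|\le\eta/4$. On $(0,b-1]$, inequalities (1) and (2) hold with a positive margin, by the definition of $g^\pm$. On $[-b,0]$, (1) holds with a margin because $w\leq0$ and $f(w)=0$. On $(-\infty,0]$, (2) holds with a margin because $w\in[\eta/2,3\eta/2]$ and $h^+<\eps$. Also $W^+\ge\eta$. We conclude using the convergence of $W_\gamma$ and $h_\gamma$ as $\gamma\to1/2$, and the fact that $W_\gamma[\mu^\pm]=0$ for $s\le-1$. \qed

\section{Barriers}\label{sec:bar}

\subsection{Bending the waves}
We fix $\kappa$ and the objects given by Proposition \ref{prop:inner}. Throughout this section, $c=c_\delta$ is a speed which tends to $0$ with $\delta$, and $\delta$ is small. We set $\gamma=\gamma(c)$ and
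\begin{equation}\label{eq:k}
k=k_\delta=\delta^{1-2\gamma}=\exp\Big(-\frac2\pi L\arctan c\Big)=\delta^{o(1)}.
\end{equation}
The one-dimensional barriers are
$$Z^\pm(s)=\delta\,W^\pm(s/\delta^2)\mp k\,s_+^{3/4}=k\int(s-\delta^2a)_+^\gamma\,\mu^\pm(a)\,da\pm\eta\delta\mp k\,s_+^{3/4}.$$
The last term will absorb the curvature. We read from this formula that
\begin{equation}\label{eq:Zlim}
k^{-1}Z^\pm(s)\longrightarrow z^\pm(s):=K^\pm s_+^{1/2}\mp s_+^{3/4}\qquad\mbox{ locally uniformly,}
\end{equation}
and that the convergence holds in $C^2_{loc}(0,\infty)$. We also have
$$|(Z^\pm)'(s)|\le Ck\big(|s|^{-3/4}+|s|^{-1/4}\big).$$
For $|s|\le b\delta^2$, the term $ks_+^{3/4}$ is $o(\delta)$. By Proposition \ref{prop:inner} (3), there is thus $\rho_1>0$, independent of $\delta$, such that $z^+$ is increasing on $[0,\rho_1]$ and
\begin{equation}\label{eq:Zsign}
Z^\pm=\pm\eta\delta\ \mbox{ for }s\le-b\delta^2,\qquad Z^+\ge\eta\delta/2\ \mbox{ for }s\le\rho_1 .
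\end{equation}
By \eqref{eq:P}, $\Lambda P_{3/4}-cP_{3/4}'\le-\frac12|s|^{-1/4}$ when $|c|\le1/3$. Combining this with \eqref{eq:Wh} and Proposition \ref{prop:inner}, we obtain
\begin{equation}\label{eq:1D}
\pm\Big(\Lambda Z^\pm-c\,(Z^\pm)'+f_\delta(Z^\pm)\Big)\ge\frac k2\,|s|^{-1/4}.
\end{equation}
This holds for all $s\ne0$ in the case of $Z^+$, and for all $s\neq0$ with $s\ge-b\delta^2$ in the case of $Z^-$.

\begin{lemma}\label{lem:curv}
Let $Z$ be locally absolutely continuous on $\RR$, with $|Z'(s)|\le N(|s|^{-3/4}+|s|^{-1/4})$. Let $d\in C^2(\overline B_\rho(x))$ with $|\nabla d(x)|=1$, and let $v$ be a bounded function on $\RR^n$, equal to $Z(d)$ in $B_\rho(x)$. If $Z'$ is H\"older continuous near $d(x)$, then
$$|\Lambda v(x)-(\Lambda Z)(d(x))|\le C(N+\|v\|_\infty),$$
where $C$ depends only on $n$, $\rho$ and $\|D^2d\|_\infty$.
\end{lemma}

\begin{proof}
Let $\ell(y)=d(x)+\nabla d(x)\cdot y$, so that $\Lambda[Z(\ell)](0)=(\Lambda Z)(d(x))$. In each of the two integrals, the region $|y|\ge\rho$ contributes $O(N+\|v\|_\infty)$. For $|y|\le r\le\rho$ we have $|d(x+y)-\ell(y)|\le Cr^2$. Hence
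\begin{align*}
\int_{B_r\setminus B_{r/2}}\frac{|Z(d(x+y))-Z(\ell(y))|}{|y|^{n+1}}\,dy&\le\frac C{r^{n+1}}\int_{|e|\le Cr^2}\int_{B_r}|Z'(\ell(y)+e)|\,dy\,de\\
&\le CNr^{1/4}.
\end{align*}
It remains to sum over $r=2^{-j}\rho$.
\end{proof}

We write $\cL v=\pa_tv+\Lambda v+f_\delta(v)$. Let $d(x,t)$ be a signed distance to a sphere, with $\pa_td=-c$. If $v=Z^\pm(d)$ in a fixed neighborhood of a point, away from the center, then \eqref{eq:1D} and Lemma \ref{lem:curv} give at that point
\begin{equation}\label{eq:nD}
\pm\cL v\ge\frac k2\,|d|^{-1/4}-C(k+\|v\|_\infty),
\end{equation}
with the same restrictions on $d$ as on $s$ in \eqref{eq:1D}.

These restrictions are harmless. Suppose that $w=w_\delta$ and a lower barrier $v$, equal to $Z^-(d)$ near $x$, first come into contact at $(x,t)$. Then $v=w\ge0$ there, so $d\ge-b\delta^2$. Also $d\ne0$, because $w$ is $C^1$ and $v$ contains the term $k\,d_+^{3/4}$. Moreover,
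\begin{equation}\label{eq:contact}
\cL v(x,t)\ge c_n\int\frac{(w-v)(y,t)}{|x-y|^{n+1}}\,dy\ge0 .
\end{equation}
In the same way, $d\neq0$ and $\cL v\le0$ at a first contact point with an upper barrier built from $Z^+$.

\subsection{Moving balls}
In this subsection $\kappa=\frac14\min(K_c,\alpha)$, and all balls have the same center $x_1$. The smallness required of $\delta$ does not depend on $x_1$, on the radii or on the time interval.

\begin{proposition}\label{prop:balls}
For every $\sigma\in(0,1)$ there exist $C_0,c_0>0$, depending only on $n$, $f$ and $\sigma$, such that the following holds for small $\delta$. Let $r(t)\ge\sigma$ be an affine function on $[t_1,t_2]$.
\begin{enumerate}
\item Assume that $r'=-c$, that $w(\cdot,t_1)\ge C_0k$ in $B_{r(t_1)+\sigma}$, and that
\begin{equation}\label{eq:supply}
\int\frac{w(y,t)}{(1+|x-y|)^{n+1}}\,dy\ge C_0k\qquad\mbox{ for }x\in B_{r(t)+\sigma},\ t\in[t_1,t_2].
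\end{equation}
Then $w(\cdot,t)\ge c_0k$ in $B_{r(t)-\sigma/2}$ for $t\in[t_1,t_2]$.
\item Assume that $r'=c$, that $w(\cdot,t_1)<\eta\delta/2$ in $B_{r(t_1)+\sigma}$, and that $w\le k/C_0$ in $\RR^n\times[t_1,t_2]$. Then $w(\cdot,t)\le\eta\delta$ in $B_{r(t)-\sigma/2}$ for $t\in[t_1,t_2]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho=\min(\sigma/2,\rho_1)$. Let $\chi\le\rho$ be smooth and nondecreasing, with $\chi(s)=s$ for $s\le\rho/2$ and $\chi$ constant for $s\ge\rho$.

(1) Take $d=r(t)-|x-x_1|$ and $v=Z^-(\chi(d))$. Then $|v|\le Ck$, and $v<0$ outside $B_{r(t)+\sigma}$. So $v<w$ at time $t_1$ if $C_0$ is large. At a first contact point we have $\cL v\le Ck$. This follows from \eqref{eq:nD} if $d\le\rho/4$. If $d>\rho/4$, it holds because $v/k$ is bounded in $C^2$ near the point and $f_\delta(v)=0$. But \eqref{eq:contact} and \eqref{eq:supply} give $\cL v\ge c_n(C_0-C)k$, a contradiction for large $C_0$. Hence $w\ge v$, and we conclude with \eqref{eq:Zlim}.

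(2) Take $d=|x-x_1|-r(t)$ and $v=Z^+(\chi(d))$. By \eqref{eq:nD}, there is $\rho_2\in(0,\rho/4)$ such that $\cL v>0$ where $0<|d|\le\rho_2$. Where $d<-\rho_2$, we have $v=\eta\delta$ and $\cL v\ge f(\eta)/\delta-Ck>0$. Where $d\ge\rho_2$, \eqref{eq:Zlim} gives $v>k/C_0\ge w$ if $C_0$ is large. Finally, $w<v$ at time $t_1$ by \eqref{eq:Zsign}. So there is no first contact point, and $w\le v$.
\end{proof}

\begin{lemma}\label{lem:burnt}
Let $\sigma,\theta>0$ and let $\delta$ be small. If $w\le\alpha\delta/2$ in $B_{2\sigma}\times[t_1,t_2]$, then $w\le\theta\delta$ in $B_\sigma\times[t_1+1,t_2]$. If in addition $w(\cdot,t_1)=0$ in $B_{2\sigma}$, this bound holds in $B_\sigma\times[t_1,t_2]$.
\end{lemma}

\begin{proof}
Compare $w$ with $\delta\big(\theta+4\alpha\sigma^{-2}(|x-x_1|-\sigma)_+^2+\alpha(t_1+1-t)_+^2\big)$ in $B_{2\sigma}$, omitting the last term in the second case. A first contact point lies in $B_{3\sigma/2}$. Since $w\le1$, we have $\pa_tw+\Lambda w\ge-C(\sigma)$ there, that is $f(w/\delta)\le C(\sigma)\delta$. This is impossible for small $\delta$, because $\theta\le w/\delta\le\alpha/2$.
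\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof1}
We now use the barriers with $c=V/L$, where $V$ is a constant. Spheres then move with speed $V$ in the variable $\tau=t/L$, and \eqref{eq:k} gives
\begin{equation}\label{eq:kV}
k_\delta\longrightarrow e^{-2V/\pi}.
\end{equation}
It is clear that $\cA$ is closed, that $\cB$ is relatively open, and that $\cB\subset\cA$. We recall from \cite{BGR} that for the unit ball, open or closed, $u_E$ is the function
\begin{equation}\label{eq:U}
U(x)=\frac{\Gamma(\frac n2)}{\sqrt\pi\,\Gamma(\frac{n-1}2)}\int_0^{(|x|^2-1)_+}\frac{ds}{\sqrt s\,(1+s)^{n/2}} .
\end{equation}
It satisfies $\Lambda U=0$ for $|x|>1$ and tends to $1$ at infinity.

\subsection{The limit equation away from the front}

\begin{lemma}\label{lem:far}
For all $T>0$ and $\theta\in[\frac12,1)$, there is $R$ such that $u_\delta(x,\tau)\ge\theta\,U(x/2R)$ in $\RR^n\times[0,T]$ for small $\delta$.
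\end{lemma}

\begin{proof}
Take $R$ so large that $w_0\ge\theta$ for $|x|\ge R$. Let $t_*\le TL$ be the last time up to which $w\ge\alpha\delta$ on $\{|x|\ge2R\}$. Until $t_*$ there is no reaction in that region, so the maximum principle gives $w\ge\theta\,U(x/2R)$. The integral in \eqref{eq:supply} is then at least $c_1/R$ for all $x$, with $c_1=c_1(n)>0$.

By \eqref{eq:kV}, we can choose $V=O(\log R)$ so that $C_0k_\delta\le\min(c_1/R,\frac12)$, where $C_0$ corresponds to $\sigma=\frac12$. For large $R$ we have $R/2-VT\ge1$. We apply Proposition \ref{prop:balls} (1) with $r(t)=R/2-Vt/L$ and any center $|x_1|\ge2R$. It gives $w\ge c_0k_\delta\gg\delta$ on $\{|x|\ge2R\}$ up to time $t_*$. Since $w$ is continuous in time for the uniform norm, $t_*=TL$.
\end{proof}

In particular, $\cA$ is bounded on bounded time intervals, and $u_*(\cdot,\tau)\to1$ at infinity.

\begin{lemma}\label{lem:qs}
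For every $\tau_0>0$, we have $\Lambda u^*(\cdot,\tau_0)\le0$ in $\RR^n$ and $\Lambda u_*(\cdot,\tau_0)\ge0$ in $\RR^n\setminus\cA(\tau_0)$. Moreover, \eqref{eq:sandwich} holds.
\end{lemma}

\begin{proof}
We have $L^{-1}\pa_\tau u_\delta+\Lambda u_\delta\le0$, with equality where $u_\delta\ge\alpha\delta$. Let a smooth function $\varphi$ touch $u_*(\cdot,\tau_0)$ strictly from below near $x_0\notin\cA(\tau_0)$. We consider minimum points of $u_\delta-\varphi+N(\tau-\tau_0)^2$ near $(x_0,\tau_0)$, and let $\delta\to0$ along a suitable sequence, and then $N\to\infty$. These points converge to $(x_0,\tau_0)$, and the values of $u_\delta$ converge to $u_*(x_0,\tau_0)>0$. The reaction term therefore vanishes at these points, and the time derivative contributes $O(N/L)$. Fatou's lemma, applied to the nonsingular part of the integral, gives the viscosity inequality. The argument for $u^*$ is the same.

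Since $u^*(\cdot,\tau_0)=0$ on $\cB(\tau_0)$, we have $u^*(\cdot,\tau_0)\le u_{\cB(\tau_0)}$ by definition. Let $v$ be any of the functions which define $u_{\cA(\tau_0)}$. Then $v-u_*(\cdot,\tau_0)$ is upper semicontinuous, is nonpositive on $\cA(\tau_0)$ and at infinity, and is a subsolution outside $\cA(\tau_0)$ (see \cite[Section 5]{CSi}). It cannot have a positive maximum, so $u_{\cA(\tau_0)}\le u_*(\cdot,\tau_0)$.
\end{proof}

\begin{lemma}\label{lem:jump}
The set $\cA$ and the complement of $\cB$ do not jump. Moreover, $\cA(0)=E_0$ and $\cB(0)=\inte E_0$.
\end{lemma}

\begin{proof}
Let $0<\tau\le T$ and $0<r<1$, and assume that $B_{3r}(x_1)\cap\cA(\tau)=\emptyset$. By Lemmas \ref{lem:far} and \ref{lem:qs}, and comparison with the Poisson integral in $B_{3r}(x_1)$, we have $u_*(\cdot,\tau)\ge c(r,T)>0$ in $\overline B_{2r}(x_1)$. So $u_\delta(\cdot,\tau)\ge c(r,T)/2$ there for small $\delta$. By Lemma \ref{lem:far}, the integral in \eqref{eq:supply} is bounded below up to time $(T+1)L$. Proposition \ref{prop:balls} (1) thus applies, with $\sigma=r/4$, initial radius $r$ and a large $V=V(r,T)$. It shows that $x_1\notin\cA(\tau')$ for $\tau<\tau'<\tau+r/(2V)$. The same argument, started at time $0$ near a point where $w_0>0$, gives $\cA(0)\subset E_0$.

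Assume next that $B_{3r}(x_1)\subset\cB(\tau)$. Since $w\le1$, Proposition \ref{prop:balls} (2) applies with $\sigma=r/4$ and with $V<0$ such that $e^{-2V/\pi}\ge2C_0$. Together with Lemma \ref{lem:burnt}, it shows that $x_1\in\cB(\tau')$ for $\tau<\tau'<\tau+r/(2|V|)$. Started at time $0$, this argument gives $\inte E_0\subset\cB(0)$. The reverse inclusions at time $0$ are obvious.
\end{proof}

\subsection{Behavior at a boundary point}
The next lemma turns information on $K[v]$ into pointwise bounds. It is a version of Caffarelli's expansion at points with a tangent ball \cite[Chapter 11]{CSa}.

\begin{lemma}\label{lem:exp}
Let $d$ be a signed distance to a sphere passing through $x_0$, and let $0\le v\le1$.
\begin{enumerate}
\item Assume that $v$ is lower semicontinuous and that $\Lambda v\ge0$ in $\{d>0\}$ near $x_0$. For every $K'<K[v](x_0)$, we have $v\ge K'd_+^{1/2}$ near $x_0$.
\item Assume that $v$ is upper semicontinuous, that $\Lambda v\le0$ in $\RR^n$, and that $\{d<0\}$ is a ball on which $v=0$. For every $K'>K[v](x_0)$, we have $v\le K'd_+^{1/2}$ near $x_0$.
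\end{enumerate}
\end{lemma}

\begin{proof}
Take $x_0=0$ and $p=\min(d_+,1)^{1/2}$. By Lemma \ref{lem:curv}, $\Lambda p$ is bounded in $\{d>0\}$ near $0$. We claim the following. Let $q$ be bounded and lower semicontinuous, with $q\ge0$ in some ball $B_\rho$ and $\Lambda q\ge-C_1$ in $B_\rho\cap\{d>0\}$. If $\int_{B_r}q\ge\beta\int_{B_r}p$ along a sequence $r\to0$, with $\beta>0$, then
$$q\ge c_2\beta\,p\quad\mbox{ near }0,\qquad c_2=c_2(n)>0 .$$

To see this, let $\zeta\geq0$ be a smooth cutoff supported in $B_1$ and equal to $1$ in $B_{1/2}$, and let $p_r=\zeta(\cdot/r)\,p$. Since $p\in C^{1/2}$ and $p(0)=0$, the product formula for $\Lambda$ gives $\Lambda p_r\le Cr^{-1/2}$ in $B_r\cap\{d>0\}$ for small $r$, with $C=C(n)$. Let $\theta=c_2\beta$. If $q-\theta p_r$ has a negative minimum in $B_\rho$, it is attained in $B_r\cap\{d>0\}$. At that point,
$$-C_1-C\theta r^{-1/2}\le\Lambda(q-\theta p_r)\le C(\rho,q)-\frac{c_n}{(2r)^{n+1}}\int_{B_r}(q-\theta p_r).$$
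Along our sequence, the last integral is at least $c(n)(\beta-\theta)r^{n+1/2}$. This is a contradiction if $c_2$ and then $r$ are small, and the claim is proved.

(1) Let $K_0$ be the lower limit of $v/p$ at $0$ within $\{d>0\}$. Suppose that $K_0+\beta<K[v](0)$ for some $\beta>0$. For every $\eps>0$, the claim applies to $q=v-(K_0-\eps)p$. It gives $K_0\ge K_0-\eps+c_2\beta$, which is absurd for small $\eps$. So $K_0\ge K[v](0)$.

(2) By \eqref{eq:U}, $v\le Cp$. Let $K_0<\infty$ be the upper limit of $v/p$ at $0$. If $K_0>K[v](0)$, the claim applied to $q=(K_0+\eps)p-v$ gives a contradiction in the same way.
\end{proof}

\subsection{The law of motion}
The following two lemmas complete the proof of Theorem \ref{thm:1}. In both proofs, $B_\rho$ stands for $B_\rho(x_0)$.

\begin{lemma}\label{lem:sub}
The set $\cA$ is a subsolution of \eqref{eq:law}.
\end{lemma}

\begin{proof}
Let $\phi$ and $(x_0,\tau_0)\in\cA$ be as in Definition \ref{def:visc} (1), and let $K=K(\cA(\tau_0),x_0)$. Suppose that $H(K)<V<V_\phi$ for some $V\in\RR$. Then $K_ce^{-2V/\pi}<K$, and we can choose $\kappa$ so small that
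$$K^-e^{-2V/\pi}<K\le K[u_*(\cdot,\tau_0)](x_0).$$
Let $\nu=\nabla_x\phi/|\nabla_x\phi|$ at $(x_0,\tau_0)$, and
$$d(x,\tau)=r-|x-x_0-r\nu|-V(\tau-\tau_0).$$
We fix $r$ small. Since $V<V_\phi$, the set $\{d\ge0,\ \tau\le\tau_0\}$ lies in $\{\phi>0\}$ near $(x_0,\tau_0)$, except for that point itself. It is therefore locally disjoint from $\cA$, with the same exception. Fix $\rho_0<r/2$ so that this holds in $\overline B_{\rho_0}$ for $\tau$ close to $\tau_0$. By Lemma \ref{lem:exp} (1), we may also assume that
\begin{equation}\label{eq:t0}
u_*>e^{-2V/\pi}z^-(d)\quad\mbox{ on }\{d\ge0\}\cap\overline B_{\rho_0}\setminus\{x_0\},\mbox{ at time }\tau_0 .
\end{equation}

For $\eps>0$, we define in $\overline B_{\rho_0}$
$$v_\delta=Z^-(d+\eps),\qquad v_0=e^{-2V/\pi}z^-(d+\eps),$$
and we set $v_\delta=-\eta\delta$, $v_0=0$ outside this ball. By \eqref{eq:nD} and Lemma \ref{lem:curv}, there is $\rho<\rho_0/2$ with the following property. In $\overline B_\rho$, for $|\tau-\tau_0|\le\rho$, $\eps\le\rho$ and $\delta$ small, we have $\cL v_\delta<0$ at every possible contact point, and $\Lambda v_0<0$ wherever $d+\eps>0$.

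By \eqref{eq:t0}, lower semicontinuity and compactness, there is a small $\theta\in(0,\rho)$ such that the alternative
\begin{equation}\label{eq:alt}
d+\eps<0\qquad\mbox{ or }\qquad u_*>v_0
\end{equation}
holds at each point of $\overline B_{\rho_0}\setminus B_\rho$, for $|\tau-\tau_0|\le\theta$ and $\eps\le\theta$. Let $\tau_1=\tau_0-\theta>0$. We fix $\eps$ so small that $\{d(\cdot,\tau_1)+\eps\ge0\}\cap\overline B_{\rho_0}$ does not meet $\cA(\tau_1)$.

We claim that \eqref{eq:alt} also holds in $\overline B_\rho$ at time $\tau_1$. Otherwise $(u_*-v_0)(\cdot,\tau_1)$ has a nonpositive global minimum at a point of $\overline B_\rho$ where $d+\eps\geq0$. There $u_*>0$, so in fact $d+\eps>0$. Lemma \ref{lem:qs} gives $\Lambda v_0\ge0$ at that point, a contradiction.

By \eqref{eq:Zlim}, \eqref{eq:Zsign} and compactness, \eqref{eq:alt} implies that for small $\delta$ we have $v_\delta<u_\delta$ at time $\tau_1$, and also outside $B_\rho$ for $|\tau-\tau_0|\le\theta$. By \eqref{eq:contact} there is no first contact in $B_\rho$. Hence $u_\delta\ge v_\delta$ for $|\tau-\tau_0|\le\theta$, and
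$$u_*(x_0,\tau_0)\ge e^{-2V/\pi}z^-(\eps)>0.$$
This contradicts $(x_0,\tau_0)\in\cA$.
\end{proof}

\begin{lemma}
The set $\cB$ is a supersolution of \eqref{eq:law}.
\end{lemma}

\begin{proof}
Let $\phi$ and $(x_0,\tau_0)\notin\cB$ be as in Definition \ref{def:visc} (2), and let $K=K(\cB(\tau_0),x_0)$. Suppose that $V_\phi<V<H(K)$, and choose $\kappa$ so that
$$K^+e^{-2V/\pi}>K\ge K[u^*(\cdot,\tau_0)](x_0).$$
With $\nu$ as before, we take
$$d(x,\tau)=|x-x_0+r\nu|-r-V(\tau-\tau_0).$$
For small $r$, the ball $\{d(\cdot,\tau_0)<0\}$ lies in $\cB(\tau_0)$. Moreover, $\{d\le0,\ \tau\le\tau_0\}$ lies in $\cB$ near $(x_0,\tau_0)$, except for that point. By Lemma \ref{lem:exp} (2), for a small $\rho_0<\frac12\min(r,\rho_1)$ we have $u^*<e^{-2V/\pi}z^+(d)$ on $\{d>0\}\cap\overline B_{\rho_0}$ at time $\tau_0$.

Let $v_\delta=Z^+(d-\eps)$ and $v_0=e^{-2V/\pi}z^+(d-\eps)$ in $\overline B_{\rho_0}$, and $v_\delta=v_0=2$ outside. As before, we choose $\rho$ so that, in $\overline B_\rho$, $\cL v_\delta>0$ where $d\ne\eps$ and $\Lambda v_0>0$ where $d>\eps$. We then choose a small $\theta$ so that $d\le\rho_1$ in $\overline B_{\rho_0}$, and so that the alternative
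\begin{equation}\label{eq:alt2}
(x,\tau)\in\cB\qquad\mbox{ or }\qquad u^*(x,\tau)<v_0(x,\tau)
\end{equation}
holds in $\overline B_{\rho_0}\setminus B_\rho$, for $|\tau-\tau_0|\le\theta$ and $\eps\le\theta$. Finally we fix $\eps$ so that $\{d\le\eps\}\cap\overline B_{\rho_0}$ lies in $\cB$ at time $\tau_1=\tau_0-\theta$.

If \eqref{eq:alt2} failed in $\overline B_\rho$ at time $\tau_1$, then $u^*-v_0$ would have a nonnegative global maximum at a point of $\overline B_\rho$ where $d>\eps$. This contradicts Lemma \ref{lem:qs}.

Near points of $\cB$ we have $u_\delta=o(\delta)$, while $v_\delta\ge\eta\delta/2$. So \eqref{eq:alt2} gives $u_\delta<v_\delta$ at time $\tau_1$ and outside $B_\rho$, for small $\delta$. There is no first contact in $B_\rho$, and we obtain $u_\delta\le\eta\delta$ in a fixed neighborhood of $(x_0,\tau_0)$. By Lemma \ref{lem:burnt}, $(x_0,\tau_0)\in\cB$, which is a contradiction.
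\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:proof2}

\subsection{The comparison principle}
Let $\cF$ be the complement of $\cB$, and suppose that $\cA$ meets $\cF$ before some time $T$. Both sets are closed, and $\cA$ is bounded on bounded time intervals. So there is $r\in(0,1)$ such that $\dist(\cA(\tau),\cF(\tau'))>r$ for all $\tau,\tau'\le r$. For a large $N\ge2$, consider on $\cA\times\cF$ the function
$$\Phi(x,\tau,x',\tau')=|x-x'|^2+N^2(\tau-\tau')^2-r^2e^{-2\tau}.$$
Among the points where $\Phi\le0$, let $(x_1,\tau_1,x_2,\tau_2)$ be one with the smallest $\tau_1$. Then $\tau_1\le T$ and $|\tau_1-\tau_2|\le r/N$, and the choice of $r$ gives $\tau_1,\tau_2\ge r/2$. Since $\cA$ does not jump, every point of $\cA$ at time $\tau_1$ is a limit of earlier points of $\cA$. Hence
\begin{equation}\label{eq:Phi}
\Phi\ge0\ \mbox{ on }\cA\times\cF\mbox{ for }\tau\le\tau_1,\qquad\Phi(x_1,\tau_1,x_2,\tau_2)=0 .
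\end{equation}

We first show that $\ell=|x_2-x_1|$ is positive. By \eqref{eq:Phi}, the slices of $\cA$ and $\cF$ at time $\min(\tau_1,\tau_2)$ are at distance at least $re^{-T}$. If $x_1=x_2$, this point belongs to one of the two sets at that time, and to the other at most $r/N$ later. For large $N$ this is impossible, since neither set jumps.

We may therefore use the test functions $\phi_1=-\Phi(\cdot,\cdot,x_2,\tau_2)$ for $\cA$ and $\phi_2=\Phi(x_1,\tau_1,\cdot,\cdot)$ for $\cB$. Their velocities are
$$V_{\phi_1}=\frac{N^2(\tau_1-\tau_2)+r^2e^{-2\tau_1}}\ell>\frac{N^2(\tau_1-\tau_2)}\ell=V_{\phi_2}.$$
On the other hand, \eqref{eq:Phi} shows that $\cA(\tau_1)+B_\ell\subset\cB(\tau_2)$. Hence
$$u_{\cB(\tau_2)}\big(\cdot+\theta(x_2-x_1)\big)\le u_{\cA(\tau_1)}\qquad\mbox{ for }0<\theta<1.$$
Integrating over balls centered at $x_1$ and letting $\theta\to1$, we get $K(\cB(\tau_2),x_2)\le K(\cA(\tau_1),x_1)$. Since $H$ is decreasing, Definition \ref{def:visc} gives $V_{\phi_1}\le V_{\phi_2}$. This contradiction proves (1).

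\subsection{Convergence}
For each $\beta$, we apply Theorem \ref{thm:1} to one initial datum with zero set $E^\beta$, and we obtain $\cA^\beta$, $\cB^\beta$ and $u_*^\beta$. Let $\beta'<\beta<\beta''$, and let $(\cA,\cB)$ be any viscosity solution starting from $E^\beta$. By (1) and \eqref{eq:sandwich},
$$\cA^{\beta'}\subset\cB\subset\cA\subset\cB^{\beta''}\subset\cA^{\beta''},\qquad u_*^{\beta'}(\cdot,\tau)\ge u_{\cB(\tau)}\ge u_{\cA(\tau)}\ge u_*^{\beta''}(\cdot,\tau).$$
In particular, the function
$$\beta\longmapsto\int_0^\infty\!\!\int_{\RR^n}e^{-|x|-\tau}\big(\mathbf 1_{\cA^\beta}-u_*^\beta\big)\,dx\,d\tau$$
is nondecreasing, so it is continuous outside a countable set. At a point of continuity, the inequalities above force $\cA=\cB=\cA^\beta$ up to null sets, and $u_{\cA(\tau)}=u_{\cB(\tau)}=u_*^\beta$ almost everywhere. For any admissible $f$ and $w_0$ with zero set $E^\beta$, \eqref{eq:sandwich} then gives $u_*=u^*=u_*^\beta$ almost everywhere. This proves (2).

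By \eqref{eq:U} and scaling, a ball of radius $R$ has
$$K=\frac{2\sqrt2\;\Gamma(\frac n2)}{\sqrt{\pi R}\;\Gamma(\frac{n-1}2)},\qquad\mbox{ so that }\quad H(K)=\frac\pi4\log\frac R{R_c}.$$
Let $R(\tau)$ solve \eqref{eq:ball}. The closed and open balls of radius $R(\tau)$, continued by the empty set if they vanish, form a viscosity solution. Indeed, the two inequalities follow by differentiating $\phi$ along the trajectory of a boundary point. At the vanishing point there is no admissible test function: for $\cA$ because $R'\to-\infty$, and for $\cB$ because its slice is empty. By (1), any viscosity solution starting from a ball lies between the solutions of this type with slightly smaller and slightly larger initial radii. Continuous dependence in \eqref{eq:ball} and \eqref{eq:sandwich} give (3).

Finally, let $E_0$ be as in (4), and let $(\cA,\cB)$ and $(\cA',\cB')$ start from $E_0$. Comparison with expanding balls gives $E_0\subset\cB(s)$ for every $s>0$. Applying (1) to the time translate of $\cB$, we get
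$$\cA'(\tau)\subset\cB(\tau+s)\qquad\mbox{ for all }\tau\ge0,\ s>0,$$
and the same holds with the two solutions exchanged. If $(\cA,\cB)$ is given by \eqref{eq:AB}, it follows that
$$u^*(\cdot,\tau+s)\le u_{\cA'(\tau)}\le u_*(\cdot,\tau-s)\qquad\mbox{ for }\tau>s.$$
We let $s\to0$ and use the continuity of translations in $L^1_{loc}$. This proves (4). \qed

\section{Asymptotic behavior for compactly supported data}\label{sec:last}
In this section we prove Theorem \ref{thm:3}. We write $t=\tau\sqrt L$ and use Proposition \ref{prop:balls} with $c=V/\sqrt L$. Spheres again move with speed $V$ in the variable $\tau$, and now
\begin{equation}\label{eq:kV2}
k_\delta=\exp\Big(-\frac2\pi V\sqrt L+o(1)\Big).
\end{equation}
We follow together the depth $r$ reached by the front and the size $e^{-a\sqrt L}$ of $w$. Let $r,a\ge0$. We call $(r,a)$ an \emph{upper state} at time $\tau$ if, at $t=\tau\sqrt L$,
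$$\sup w\le e^{-(a-o(1))\sqrt L},\qquad w=o(\delta)\mbox{ uniformly on }\{D\le s\}\mbox{ for each }s<r .$$
We call it a \emph{lower state} if $w\ge e^{-(a+o(1))\sqrt L}$ on each compact subset of $\Omega_r$ at that time. At $\tau=0$, the pair $(0,0)$ is a state of both kinds.

\begin{lemma}\label{lem:up}
Let $(r,a)$ be an upper state at time $\tau$, with $r<R$, and let $0<\eps\le1$. Then $\big(r+\frac\pi2a\eps,\ a+\lambda(r-\eps)\eps\big)$ is an upper state at time $\tau+\eps$.
\end{lemma}

\begin{proof}
Take $V$ slightly smaller than $\frac\pi2a$. Since $\sup w$ is nonincreasing in time, \eqref{eq:kV2} gives $\sup w=o(k_\delta)$ from time $\tau$ on. Proposition \ref{prop:balls} (2) therefore applies, with a small $\sigma$, to any ball whose closure lies in $\{D<r\}$.

We have $\{D<r\}+B_s=\{D<r+s\}$ for all $s>0$. When $r=0$, this uses the fact that $\Omega$ is the interior of its closure. Fix $\tilde r<r+\frac\pi2a\eps$. We apply the proposition to finitely many balls as above, and to all unit balls centered in $\{D\le-3\}$. If $V$ is close enough to $\frac\pi2a$, we find that $w\le\eta\delta$ on $\{D\le r-\eps\}$ during the whole step. With Lemma \ref{lem:burnt}, we also find that $w=o(\delta)$ on $\{D\le\tilde r\}$ at the end of the step.

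During the step, $w-\eta\delta$ is thus a subsolution of the linear Dirichlet problem in $\Omega_{r-\eps}$. The $L^\infty$ norm of the Dirichlet semigroup in this bounded set is at most $Ce^{-\lambda(r-\eps)t}$. This gives the bound on $\sup w$, because $\delta=e^{-L}$ is negligible.
\end{proof}

\begin{lemma}\label{lem:low}
Let $(r,a)$ be a lower state at time $\tau$, and assume that
$$r+\frac\pi2\tilde a\eps<\tilde r<R,\qquad\tilde a>a+\lambda(\tilde r)\eps .$$
Then $(\tilde r,\tilde a)$ is a lower state at time $\tau+\eps$.
\end{lemma}

\begin{proof}
Choose $V$ with $\frac\pi2\tilde a<V<(\tilde r-r)/\eps$. Choose also a smooth open set $\Omega'\Subset\Omega_{\tilde r}$ whose first eigenvalue $\lambda'$ satisfies $a+\lambda'\eps<\tilde a$, and let $\varphi\ge0$ be a first eigenfunction. Let $t_*\le(\tau+\eps)\sqrt L$ be the last time of the step up to which $w\ge\alpha\delta$ on $\overline{\Omega'}$. Until $t_*$, $w$ solves the linear equation in $\Omega'$, so that
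$$w\ge e^{-(a+\lambda'\eps+o(1))\sqrt L}\,\varphi .$$
By \eqref{eq:kV2}, the inequality in \eqref{eq:supply} then holds for all $x\in\Omega$ up to time $t_*$.

Let $\sigma>0$ satisfy $3\sigma<\min(1,\tilde r-r-V\eps)$. We apply Proposition \ref{prop:balls} (1) with any center $x_1\in\overline{\Omega_{\tilde r}}$ and initial radius $D(x_1)-r-2\sigma$. It gives $w\ge c_0k_\delta\gg\delta$ on $\overline{\Omega_{\tilde r}}$ up to time $t_*$. Hence $t_*$ is the end of the step. The lemma follows by letting $V$ decrease to $\frac\pi2\tilde a$.
\end{proof}

We can now conclude. Fix $\tau<T_*$, and let $\eps=\tau/N$ with $N$ a large integer. Starting from $(r_0,a_0)=(0,0)$, Lemma \ref{lem:up} produces upper states at the times $j\eps$, given by
$$r_{j+1}=r_j+\tfrac\pi2a_j\eps,\qquad a_{j+1}=a_j+\lambda(r_j-\eps)\,\eps .$$
Lemma \ref{lem:low} produces lower states, given by
$$a_{j+1}=a_j+\big(\lambda(r_j+\sqrt\eps)+\eps\big)\eps,\qquad r_{j+1}=r_j+\big(\tfrac\pi2a_{j+1}+\eps\big)\eps .$$
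Both recursions are valid for small $\eps$, as long as $r_j$ stays below a fixed number in $(r(\tau),R)$. In that range $\lambda$ is monotone, and it is bounded above and below by positive constants.

The piecewise linear interpolations of the two schemes are therefore uniformly Lipschitz. Any limit $(\bar r,\bar a)$ satisfies $\bar r'=\frac\pi2\bar a$ and $\lambda(\bar r^-)\le\bar a'\le\lambda(\bar r^+)$. In particular $\bar r$ is strictly increasing. Since $\lambda$ has at most countably many jumps, $\bar a'=\lambda(\bar r)$ almost everywhere. So $\bar r$ is the solution of \eqref{eq:newton}. Both schemes thus reach time $\tau$, and their final states converge to $\big(r(\tau),\frac2\pi r'(\tau)\big)$ as $N\to\infty$. This proves the first two assertions of Theorem \ref{thm:3}, and it shows that $\liminf T_\delta/\sqrt L\ge T_*$.

Finally, let $\eps\in(0,1)$. If $\tau$ is close enough to $T_*$, we have an upper state $(r,a)$ at time $\tau$ with $r<R<r+\frac\pi2a\eps$, because $r'(\tau)$ is positive and increasing. By Lemma \ref{lem:up}, $w=o(\delta)$ uniformly in $\RR^n$ at time $(\tau+\eps)\sqrt L$. Hence $\limsup T_\delta/\sqrt L\le T_*$, and the proof of Theorem \ref{thm:3} is complete. \qed

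\begin{thebibliography}{CCM}

\bibitem[Bar]{Bar} G. I. Barenblatt, \emph{The mathematical theory of equilibrium cracks in brittle fracture}, Adv. Appl. Mech. 7 (1962).

\bibitem[BP]{BP} G. Barles and B. Perthame, \emph{Exit time problems in optimal control and vanishing viscosity method}, SIAM J. Control Optim. 26 (1988).

\bibitem[BS]{BS} G. Barles and P. E. Souganidis, \emph{A new approach to front propagation problems: theory and applications}, Arch. Rational Mech. Anal. 141 (1998).

\bibitem[BCN]{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in Analysis and Partial Differential Equations, Dekker, 1990.

\bibitem[BGR]{BGR} R. M. Blumenthal, R. K. Getoor and D. B. Ray, \emph{On the distribution of first hits for the symmetric stable processes}, Trans. Amer. Math. Soc. 99 (1961).

\bibitem[BM]{BM} E. A. Brener and V. I. Marchenko, \emph{Frictional shear cracks}, JETP Lett. 76 (2002).

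\bibitem[CCM]{CCM} X. Cabr\'e, N. C\'onsul and J. V. Mand\'e, \emph{Traveling wave solutions in a half-space for boundary reactions}, Anal. PDE 8 (2015).

\bibitem[CSM]{CSM} X. Cabr\'e and J. Sol\`a-Morales, \emph{Layer solutions in a half-space for boundary reactions}, Comm. Pure Appl. Math. 58 (2005).

\bibitem[CMS]{CMS} L. Caffarelli, A. Mellet and Y. Sire, \emph{Traveling waves for a boundary reaction-diffusion equation}, Adv. Math. 230 (2012); arXiv:1101.4381.

\bibitem[CRS]{CRS} L. Caffarelli, J.-M. Roquejoffre and Y. Sire, \emph{Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).

\bibitem[CSa]{CSa} L. Caffarelli and S. Salsa, \emph{A Geometric Approach to Free Boundary Problems}, Amer. Math. Soc., 2005.

\bibitem[CSi]{CSi} L. Caffarelli and L. Silvestre, \emph{Regularity theory for fully nonlinear integro-differential equations}, Comm. Pure Appl. Math. 62 (2009).

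\bibitem[CV]{CV} L. Caffarelli and J. L. V\'azquez, \emph{A free-boundary problem for the heat equation arising in flame propagation}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem[Car]{Card} P. Cardaliaguet, \emph{On front propagation problems with nonlocal terms}, Adv. Differential Equations 5 (2000).

\bibitem[CL]{CL} P. Cardaliaguet and O. Ley, \emph{Some flows in shape optimization}, Arch. Ration. Mech. Anal. 183 (2007).

\bibitem[FB]{FB} J. Fern\'andez Bonder, \emph{The high activation energy limit of an equidiffusional flame model: rate of convergence and a convergent front-following scheme}, arXiv:2611.38249.

\bibitem[FR]{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{The obstacle problem for the fractional Laplacian with critical drift}, Math. Ann. 371 (2018).

\bibitem[GH]{GH} C. Gui and T. Huan, \emph{Traveling wave solutions to some reaction diffusion equations with fractional Laplacians}, Calc. Var. Partial Differential Equations 54 (2015).

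\bibitem[IS]{IS} C. Imbert and P. E. Souganidis, \emph{Phasefield theory for fractional diffusion-reaction equations and applications}, arXiv:0907.5524.

\bibitem[Lan]{Lan} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem[MRS]{MRS} A. Mellet, J.-M. Roquejoffre and Y. Sire, \emph{Existence and asymptotics of fronts in non local combustion models}, Commun. Math. Sci. 12 (2014).

\bibitem[PSS]{PSS} A. Petrosyan, W. Shi and Y. Sire, \emph{Singular perturbation problem in boundary/fractional combustion}, Nonlinear Anal. 138 (2016); arXiv:1508.04583.

\bibitem[Ric]{Rice} J. R. Rice, \emph{A path independent integral and the approximate analysis of strain concentration by notches and cracks}, J. Appl. Mech. 35 (1968).

\bibitem[Wei]{W} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003).

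\bibitem[ZZ]{ZZ} Y. P. Zhang and A. Zlato\v s, \emph{Optimal estimates on the propagation of reactions with fractional diffusion}, arXiv:2105.12800.

\end{thebibliography}

\end{document}
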